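\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{thm}{section}
\newtheorem{dfn}{Definition}
\numberwithin{dfn}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}

\title[A Faber-Krahn inequality for the normalized $p$-Laplacian]{A Faber-Krahn inequality for the normalized $p$-Laplacian in simply connected planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the principal Dirichlet eigenvalue of the normalized $p$-Laplacian. G.~Crasta, I.~Fragal\`a and B.~Kawohl raised the problem of proving that the ball minimizes it for a given volume. We solve this problem for simply connected planar domains and every $1<p<\infty$, with no assumption of convexity or smoothness. We obtain the same result for the minimal Pucci operator, for every ellipticity ratio. The proof uses the level lines of the logarithmic gradient of the eigenfunction.
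\end{abstract}

\maketitle

\section{Introduction}

\subsection{Two non-variational operators}

This paper proves a \emph{Faber-Krahn inequality} (Theorem \ref{thmFK}) for two operators whose principal eigenvalue is not given by a Rayleigh quotient. The first one is the normalized $p$-Laplacian, which governs tug-of-war games with noise \cite{PS}. For $1<p<\infty$, it is defined by
\[
\Delta_p^Nu:=\frac1p|\nabla u|^{2-p}\,\mathrm{div}\left(|\nabla u|^{p-2}\nabla u\right)=\frac1p\left(\Delta u+(p-2)D^2u(e,e)\right),
\]
where $e=\nabla u/|\nabla u|$ and $\Delta=\partial_1^2+\partial_2^2$. The second one is the minimal Pucci operator with ellipticity ratio $\theta\in\,]0,1]$,
\[
\mathcal M^-_\theta u:=\min\left\{\mathrm{tr}(b\,D^2u)\,:\,b=b^T,\ \theta I\le b\le I\right\}.
\]
Throughout the paper, $\F$ stands for either $p\,\Delta^N_p$ or $\mathcal M^-_\theta$.

Let $\Omega\subset\mathbb R^2$ be a bounded domain, that is, a bounded, open and connected set. A continuous function $u$ on $\Omega$ is a (viscosity) \emph{supersolution} for $\Lambda\in\mathbb R$ if
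\begin{equation}\label{eqSuper}
\F\varphi(x)+\Lambda u(x)\le0
\end{equation}
whenever $\varphi$ is of class $C^2$ and $u-\varphi$ has a local minimum at $x$. If $\F=p\,\Delta^N_p$ and $\nabla\varphi(x)=0$, Inequality \eqref{eqSuper} is required to hold for some unit vector $e$. Following \cite{BNV,BD}, the \emph{principal eigenvalue} is
\[
\Lambda(\Omega):=\sup\left\{\Lambda\,:\,\mbox{there is a positive supersolution for $\Lambda$ in }\Omega\right\}.
\]
The product $\Lambda(\Omega)|\Omega|$ is invariant under dilations. The principal eigenvalue of $\Delta_p^N$ itself is $\lambda_p(\Omega)=\Lambda(\Omega)/p$.

\subsection{The case of a disk}\label{subsecDisk}

Let us describe the radial solution $u_*(|x|)$ of $\F u+u=0$, and denote by $R_*$ its first zero.

For $\F=p\,\Delta^N_p$, the equation reads $(p-1)u_*''+u_*'/r+u_*=0$. Therefore (see also \cite{KKK})
\[
u_*(r)=r^{-s}J_s\left(\frac r{\sqrt{p-1}}\right),\qquad R_*=\sqrt{p-1}\,j_{s,1},\qquad s:=\frac{2-p}{2(p-1)},
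\]
where $j_{s,1}$ is the first positive zero of the Bessel function $J_s$.

For $\F=\mathcal M^-_\theta$, let $t_1\approx1.84$ be the first positive zero of $J_1'=-J_0''$. We take $u_*=J_0$ in $[0,t_1]$, and we continue it as a $C^2$ solution of $\theta u_*''+u_*'/r+u_*=0$.

In both cases, the disk of radius $R_*$ has principal eigenvalue $1$ (Corollary \ref{corDisk}). We write $\Omega^*$ for a disk with the same area as $\Omega$, so that
\[
\Lambda(\Omega^*)=\frac{\pi R_*^2}{|\Omega|}.
\]

\subsection{Review of eigenvalue bounds}

For $p=2$ or $\theta=1$, the operator $\F$ is the Laplacian and the inequality $\Lambda(\Omega)\ge\Lambda(\Omega^*)$ is the theorem of Faber and Krahn. Its usual proof rearranges the eigenfunction in the Rayleigh quotient, and so does not extend to other values of the parameters.

G.~Crasta, I.~Fragal\`a and B.~Kawohl \cite{CFK} obtained, in any dimension, a lower bound on $\lambda_p(\Omega)$ in terms of $|\Omega|$, with a non-optimal constant. They discussed the following question and left it open.

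\begin{prob}\label{probFK}
Does the ball minimize $\lambda_p$ among domains of given volume?
\end{prob}

Crasta and Fragal\`a \cite{CF} then proved a Brunn-Minkowski inequality for the principal eigenvalue, which covers both of our operators. Inequalities of that type compare a convex domain with the disk having the same mean width, which is larger than $\Omega^*$. For Pucci operators, the eigenvalue theory is developed in \cite{BEQ}, and I.~Birindelli and F.~Leoni \cite{BL} studied a minimization problem for the maximal operator within an explicit family of planar domains. We are not aware of a published sharp bound in terms of the area when $p\neq2$ or $\theta\neq1$.

As $p\to1$, the operator $\Delta_p^N$ only retains the curvature of the level lines. In this limit, Problem \ref{probFK} is formally related to the theorem of G.~Pestov and V.~Ionin \cite{PI}: a Jordan curve whose curvature is at most $1/r$ in absolute value encloses a disk of radius $r$. This indicates that the topology of $\Omega$ should matter for small $p$.

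\subsection{Main result and outline of the paper}

\begin{thm}\label{thmFK}
Let $\Omega\subset\mathbb R^2$ be a bounded and simply connected domain. Let $\F=p\,\Delta^N_p$ with $1<p<\infty$, or $\F=\mathcal M^-_\theta$ with $0<\theta\le1$. Then
\begin{equation}\label{eqFK}
\Lambda(\Omega)\ge\Lambda(\Omega^*).
\end{equation}
If equality holds, $\Omega$ is contained in a disk having the same area. In particular, disks are the only Lipschitz domains in this class for which equality holds.
\end{thm}

For the normalized $p$-Laplacian, Inequality \eqref{eqFK} reads
\[
\lambda_p(\Omega)\,|\Omega|\ge\pi\,\frac{p-1}{p}\,j_{s,1}^2,\qquad s=\frac{2-p}{2(p-1)}.
\]

\begin{rem}
Theorem \ref{thmFK} says nothing about higher dimensions or about domains with holes. An elementary example shows that some topological hypothesis is needed when $p<4/3$. The radial equation is then that of the Laplacian in dimension $N=p/(p-1)>4$. Cutting off $u_*$ between $\eta$ and $2\eta$, we see that its first Dirichlet eigenvalue in $]\eta,R_*[$ is at most $1+O(\eta^{N-2})$. By the maximum principle of \cite{BD}, this bounds the principal eigenvalue of the annulus $\{\eta<|x|<R_*\}$ from above. Since that annulus has area $\pi(R_*^2-\eta^2)$, it violates \eqref{eqFK} for small $\eta$.
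\end{rem}

We treat both operators through a family of smooth equations, and we compare a solution $u$ with the radial one. At each point $x$, the value of $\nabla u/u$ is matched by exactly one translate of the radial solution. We denote its center by $c(x)$ and we set $\rho(x)=|x-c(x)|$. Our goal is to show that
\[
|\{\rho<r\}|\ge\pi r^2
\]
for all $r$ up to the radius of the model disk.

In Section \ref{secLevelLines}, we show that the \emph{center map} $c$ reverses orientation, and we derive an identity on each level line of $\rho$ (Proposition \ref{propIdentity}). This identity contains a coefficient $\kappa(r)$, which depends only on the radial solution. Where $\kappa\ge1$, it directly yields the differential inequality we need. The difficulty lies in the levels where $\kappa<1$, which occur for every $p<2$ and for small $\theta$. There, the area covered by $c$ enters with the wrong sign.

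In Section \ref{secIso}, we bound this area by the length of the image of the level line. The classical isoperimetric inequality is too weak for long curves. However, $c$ reverses orientation while moving points by less than $r$, so that it cannot properly cover a disk of radius $r$. This gives an inequality of Bonnesen type (Proposition \ref{propCenterIso}), which is sufficient. In Section \ref{secRiccati}, we study the radial problem and conclude. Existence and stability questions are dealt with in Appendices \ref{appExistence} and \ref{appLimit}.

Several ingredients have precedents. H.~Ammari and J.~Qiu \cite{AQ} proved the Faber-Krahn inequality for a planar Dirac operator by combining a degree argument with the level lines of the quotient of the spinor components. Comparison with the radial solution having the same $1$-jet is used for rigidity theorems in \cite{GM,EM}. A barrier for a Riccati equation serves to fix a sign in the method of level lines in \cite{CLPS}, as it does in our Lemma \ref{lemAdmissible}. Islands come from Ahlfors' theory of covering surfaces \cite{A}, and the proof of Proposition \ref{propIslands} adapts Santal\'o's proof of Bonnesen's inequality \cite[Chapter 7]{S}.

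\section{Method of level lines}\label{secLevelLines}

\subsection{A family of smooth equations}

We call \emph{weight} a $C^\infty$ function $\eps:[0,\infty[\,\to\,]0,\infty[$ which equals $1$ near $0$ and is constant near $\infty$. We set $m:=\min\eps$, $M:=\max\eps$ and
\[
a(\xi):=I+\left(\eps(|\xi|)-1\right)\frac{\xi\otimes\xi}{|\xi|^2},\qquad a(0):=I.
\]
The matrix $a$ is smooth in $\xi\in\mathbb R^2$, and $mI\le a\le MI$. We consider solutions $u\in C^\infty(\overline\Omega)$ of
\begin{equation}\label{eqPDE}
\left\{\begin{array}{rl}
\mathrm{tr}\left(a(\nabla u/u)\,D^2u\right)+u=0&\mbox{ in }\Omega,\\
u>0&\mbox{ in }\Omega,\\
u=0&\mbox{ on }\partial\Omega.
\end{array}\right.
\end{equation}
If $u$ is radial, the function $T=-u'/u$ satisfies the Riccati-type equation
\begin{equation}\label{eqRiccati}
\eps(T)\left(T'-T^2\right)+\frac Tr=1.
\end{equation}
The \emph{profile} of $\eps$ is the maximal solution $T:[0,R[\,\to\mathbb R$ of \eqref{eqRiccati} which coincides with $J_1/J_0$ near $0$.

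\begin{dfn}\label{dfnAdmissible}
The weight $\eps$ is \emph{admissible} if its profile satisfies
\[
0<\frac Tr\le\max\{1,\eps(T)\}\,T'\quad\mbox{in }]0,R[.
\]
\end{dfn}

In that case, $T$ is an increasing diffeomorphism from $[0,R[$ onto $[0,\infty[$. We define two positive functions of $r$,
\[
q:=\frac{T}{r\,T'}\qquad\mbox{and}\qquad\kappa:=\frac{\eps(T)}{q},
\]
both of which tend to $1$ as $r\to0$. Admissibility gives $q\le\max\{1,\eps(T)\}$, and hence
\begin{equation}\label{eqAlternative}
\kappa(r)<1\quad\Longrightarrow\quad q(r)\le1.
\end{equation}

In the rest of Section \ref{secLevelLines} and in Section \ref{secIso}, $\eps$ is an admissible weight, $\Omega$ is a bounded and simply connected domain with a $C^\infty$ boundary, and $u$ solves \eqref{eqPDE}. We will prove the following comparison result.

\begin{thm}\label{thmComparison}
For all $r\in\,]0,R[$,
\[
\left|\left\{x\in\Omega\,:\,|\nabla u(x)|<T(r)\,u(x)\right\}\right|\ge\pi r^2.
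\]
In particular, $|\Omega|\ge\pi R^2$.
\end{thm}

\subsection{The center map}

Let us set
\[
Z:=-\frac{\nabla u}{u}\qquad\mbox{and}\qquad\rho:=T^{-1}(|Z|).
\]
Where $\nabla u\neq0$, we use the positively oriented orthonormal frame $(\nu,\tau)$ with $\nu:=-\nabla u/|\nabla u|$. By Hopf's lemma, $\nabla u\ne0$ on $\partial\Omega$. Thus $\nu$ is the outer normal there, and $\rho$ tends to $R$ at the boundary.

\begin{dfn}
The \emph{center map} $c:\Omega\to\mathbb R^2$ is defined by
\[
c(x):=x-\rho(x)\,\nu(x),
\]
with $c(x):=x$ where $\nabla u(x)=0$.
\end{dfn}

The map $c$ is smooth. Indeed, $J_1/J_0$ is odd and analytic with derivative $1/2$ at $0$, so that $\rho/|Z|$ is a smooth function of $|Z|^2$.

Where $Z\neq0$, let $z_{11},z_{12},z_{22}$ be the entries of the symmetric matrix $\nabla Z=-D^2u/u+Z\otimes Z$ in the frame $(\nu,\tau)$. We set
\[
X:=\frac{z_{11}}{T'(\rho)}\qquad\mbox{and}\qquad Y:=\frac{z_{12}}{T'(\rho)}.
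\]
In pointwise formulas, $T$, $q$ and $\kappa$ are evaluated at $\rho$.

\begin{lem}\label{lemDifferential}
Where $Z\neq0$, we have $\nabla\rho=X\nu+Y\tau$ and, in the frame $(\nu,\tau)$,
\begin{equation}\label{eqDc}
\nabla c=\begin{pmatrix}1-X&-Y\\-Y/q&\kappa(X-1)\end{pmatrix}.
\end{equation}
Consequently, the function $w:=-\det\nabla c$ is given by
\begin{equation}\label{eqW}
w=\kappa(X-1)^2+\frac{Y^2}{q},
\end{equation}
and we have, in all of $\Omega$,
\begin{equation}\label{eqQR}
|\nabla c|^2\le\max\left\{\kappa+\kappa^{-1},\,q+q^{-1}\right\}w.
\end{equation}
\end{lem}

\begin{proof}
The differential equation in \eqref{eqPDE} can be written $z_{22}+\eps z_{11}=1+\eps T^2$, while \eqref{eqRiccati} gives $T/\rho+\eps T'=1+\eps T^2$. Subtracting, we find
\[
\frac{\rho}{T}\,z_{22}=1-\kappa(X-1).
\]
Since $Z=T(\rho)\nu$, we have $T'\,\nabla\rho=z_{11}\nu+z_{12}\tau$. Moreover $d\nu=\tau\,\omega$, where the $1$-form $\omega$ is dual to the vector $(z_{12}\nu+z_{22}\tau)/T$. Therefore
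\[
\rho\,\omega(\nu)=\frac Yq\qquad\mbox{and}\qquad\rho\,\omega(\tau)=1-\kappa(X-1).
\]
Formula \eqref{eqDc} follows from $dc=dx-\nu\,d\rho-\tau\,\rho\,\omega$. It implies \eqref{eqW}, and also \eqref{eqQR} where $Z\ne0$. The equation prevents $u$ from being locally constant, so that \eqref{eqQR} extends to $\Omega$ by continuity.
\end{proof}

\subsection{An identity on the level lines}

For $r\in\,]0,R[$, the set $\Omega_r:=\{\rho<r\}$ is non-empty and relatively compact in $\Omega$. We define
\[
G(r):=|\Omega_r|-\pi r^2,\qquad D(r):=\int_{\Omega_r}w\,dx,\qquad h(r):=\frac{G(r)+D(r)}{r}.
\]
The function $D$ is non-negative and non-decreasing. Theorem \ref{thmComparison} states that $G\ge0$.

By Sard's theorem, almost every $r$ is a regular value of $\rho$. For such a value, $\Gamma_r:=\{\rho=r\}$ is a smooth compact curve, which we orient as the boundary of $\Omega_r$. We equip it with the measure $d\sigma:=d\mathcal H^1/|\nabla\rho|$ and we set
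\[
\gamma(r):=\int_{\Gamma_r}d\sigma,\qquad W(r):=\int_{\Gamma_r}w\,d\sigma.
\]
The coarea formula gives, in the sense of measures on $]0,R[$,
\begin{equation}\label{eqCoarea}
dG\ge\left(\gamma(r)-2\pi r\right)dr.
\end{equation}

\begin{prop}\label{propIdentity}
Let $r$ be a regular value of $\rho$, and let $\beta:=w+\kappa(X-1)$. Then, along $\Gamma_r$,
\begin{equation}\label{eqTangent}
dc=(-Y\nu+\beta\tau)\,d\sigma.
\end{equation}
Furthermore, $\int_{\Gamma_r}\beta\,d\sigma=h$ and
\begin{equation}\label{eqIdentity}
\kappa\,(\gamma-2\pi r)=W+(\kappa-1)\,h.
\end{equation}
\end{prop}

\begin{proof}
Along $\Gamma_r$, we have $dx=(-Y\nu+X\tau)\,d\sigma$. Applying the matrix \eqref{eqDc}, we get \eqref{eqTangent}. Since $dc=dx-r\tau\,\omega$ on $\Gamma_r$, we also get $r\,\omega=(X-\beta)\,d\sigma$.

The form $\omega$ is the differential of the argument of $\nu$. It is therefore smooth and closed in $\overline\Omega\setminus\Omega_r$. Since $\partial\Omega$ is a single Jordan curve with outer normal $\nu$, Stokes' formula gives $\int_{\Gamma_r}\omega=\int_{\partial\Omega}\omega=2\pi$. Thus
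\begin{equation}\label{eqDegree}
\int_{\Gamma_r}(X-\beta)\,d\sigma=2\pi r.
\end{equation}
Next, we use Stokes' formula in $\Omega_r$, with $c=x-r\nu$ and $\nu\wedge dx=X\,d\sigma$ on $\Gamma_r$:
\[
-D=\frac12\int_{\Gamma_r}c\wedge dc=|\Omega_r|-r\int_{\Gamma_r}X\,d\sigma+\pi r^2.
\]
This means that $\int_{\Gamma_r}X\,d\sigma=h+2\pi r$. By \eqref{eqDegree}, $\int_{\Gamma_r}\beta\,d\sigma=h$. Integrating the definition of $\beta$, we finally obtain $h=W+\kappa(h+2\pi r-\gamma)$, which is \eqref{eqIdentity}.
\end{proof}

We denote by $\ell(r):=\int_{\Gamma_r}|dc|$ the length of the image of $\Gamma_r$, counted with multiplicity.

\begin{prop}\label{propLength}
Let $r$ be a regular value of $\rho$ such that $\kappa(r)<1$ and $\gamma(r)<2\pi r$. Then $h(r)>0$ and
\[
\ell(r)^2<2\pi r\,h(r)+h(r)^2.
\]
\end{prop}

\begin{proof}
By \eqref{eqIdentity}, $0\le W<(1-\kappa)h$. Hence $h>0$ and $W<h$.

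According to \eqref{eqAlternative}, $q\le1$, so that $Y^2\le w-\kappa(X-1)^2$. Since $\kappa^2\le\kappa$, it follows that
\[
Y^2+\beta^2\le w+w^2+2\kappa(X-1)w=w\,(1+2\beta-w).
\]
The last factor is positive, because $1+2\beta-w\ge1+\kappa(X^2-1)\ge1-\kappa$. From \eqref{eqTangent} and the Cauchy-Schwarz inequality, we deduce
\[
\ell^2\le W\,(\gamma+2h-W)\le W\gamma+h^2<2\pi r\,h+h^2.\qedhere
\]
\end{proof}

\section{An isoperimetric inequality for the center map}\label{secIso}

\subsection{Holomorphic maps without islands}

Let $\mathbb D$ be the unit disk and let $F$ be holomorphic in $\mathbb D$. An \emph{island} of $F$ over an open disk $B$ is a connected component of $F^{-1}(B)$ which is relatively compact in $\mathbb D$.

\begin{prop}\label{propIslands}
Let $F$ be continuous in $\overline{\mathbb D}$ and holomorphic in $\mathbb D$. Assume that the curve $F|_{\partial\mathbb D}$ has finite length $L$, and that $F$ has no island over any disk of radius $r$. Then $S:=\int_{\mathbb D}|F'|^2$ satisfies
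\begin{equation}\label{eqBonnesen}
L^2\ge2\pi S+\frac{S^2}{r^2}.
\end{equation}
\end{prop}

\begin{proof}
We can assume that $F$ is not constant. For $0<\lambda<1$, the map $F(\lambda\,\cdot)$ has no island over disks of radius $r$. Its boundary curve has length at most $L$, being a convolution of $F|_{\partial\mathbb D}$ with the Poisson kernel. It is therefore enough to treat the case where $F$ is holomorphic near $\overline{\mathbb D}$ and $F'\neq0$ on $\partial\mathbb D$.

Let us first assume that $F(\partial\mathbb D)$ lies in a closed disk of radius $r$, centered at $z$. Then
\[
S=\frac12\int_{\partial\mathbb D}(F-z)\wedge dF\le\frac{rL}2.
\]
The isoperimetric inequality for the signed area of a closed curve gives $4\pi S\le L^2$. Averaging $L^2\ge4S^2/r^2$ and $L^2\ge4\pi S$, we obtain \eqref{eqBonnesen}.

We now assume that there is no such disk. For almost every $z\in\mathbb C$, the circle $C_z$ of center $z$ and radius $r$ avoids the critical values of $F$ and meets the curve $F|_{\partial\mathbb D}$ transversally, at $n(z)$ values of the parameter. The set
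\[
U_z:=\left\{\zeta\in\overline{\mathbb D}\,:\,|F(\zeta)-z|\le r\right\}
\]
is then a compact surface with $n(z)$ corners, and $U_z\cap\partial\mathbb D$ consists of $n(z)/2$ arcs. Since there are no islands, each component of $U_z$ contains one of these arcs. Hence the Euler characteristic satisfies
\begin{equation}\label{eqEuler}
\chi(U_z)\le\frac{n(z)}2.
\end{equation}

We apply the Gauss-Bonnet formula to $U_z$, with the flat metric $|F'||d\zeta|$. Let $\mathfrak b(z)$ be the number of zeros of $F'$ in $U_z$, counted with multiplicity, and let $k$ be the curvature of the curve $F|_{\partial\mathbb D}$. Let $\mathcal N$ be the multiplicity function of $F$, and let $\phi_i\in\,]0,\pi[$ be the angles between the oriented tangents at the corners. Then
\begin{equation}\label{eqGB}
2\pi\chi(U_z)=\left(\int_{U_z\cap\partial\mathbb D}k\,|dF|-2\pi\mathfrak b(z)\right)+\frac1r\int_{C_z}\mathcal N\,d\mathcal H^1+\sum_{i=1}^{n(z)}\phi_i.
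\end{equation}
Let us integrate with respect to $z$. A given point of $\overline{\mathbb D}$ belongs to $U_z$ for $z$ in a set of area $\pi r^2$. By the Gauss-Bonnet formula for $\overline{\mathbb D}$, the term in parentheses therefore contributes $\pi r^2\cdot2\pi$. The second term contributes $2\pi\int\mathcal N=2\pi S$.

To count the corners, we write $z=F(\zeta)+re^{i\alpha}$ with $\zeta\in\partial\mathbb D$. With respect to $|dF|\,d\alpha$, this map has Jacobian $r\sin\phi$. For a fixed $\zeta$, the angle $\phi$ runs twice over $]0,\pi[$. Thus
\[
\int n(z)\,dz=2rL\int_0^\pi\sin\phi\,d\phi=4rL,\qquad\int\sum_i\phi_i\,dz=2rL\int_0^\pi\phi\sin\phi\,d\phi=2\pi rL.
\]
From \eqref{eqEuler} and \eqref{eqGB}, we conclude that $\pi r^2+S+rL\le2rL$. This means $L\ge S/r+\pi r$, which implies \eqref{eqBonnesen}.
\end{proof}

\subsection{Application to the center map}

\begin{lem}\label{lemJordan}
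If $r$ is a regular value of $\rho$, every component of $\Omega_r$ is a Jordan domain.
\end{lem}

\begin{proof}
Otherwise, some component has a hole $V$. Since $\Omega$ is simply connected, $V$ is relatively compact in $\Omega$. We have $|Z|=T(r)$ on $\partial V$, and $|Z|>T(r)$ at the points of $V$ close to $\partial V$.

The function $v:=-\log u$ satisfies $\nabla v=Z$ and
\[
\mathrm{tr}\left(a(\nabla v)\,D^2v\right)=1+\eps(|\nabla v|)\,|\nabla v|^2.
\]
By differentiation, each directional derivative of $v$ solves a linear elliptic equation without zero-order term. The maximum principle gives $|Z|\le T(r)$ in $V$, a contradiction.
\end{proof}

\begin{prop}\label{propCenterIso}
For every regular value $r$ of $\rho$,
\[
\ell(r)^2\ge2\pi D(r)+\frac{D(r)^2}{r^2}.
\]
\end{prop}

\begin{proof}
The function $S\mapsto(2\pi S+S^2/r^2)^{1/2}$ is subadditive, since its quotient by $S$ is decreasing. It is therefore enough to prove the inequality for each component $E$ of $\Omega_r$. We can assume that $c$ is not constant in $E$.

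Let us identify $\mathbb R^2$ with $\mathbb C$. By \eqref{eqQR}, the complex conjugate $\overline c$ is quasiregular in $E$. According to the Sto\"ilow factorization theorem \cite[Section 5.5]{AIM}, $\overline c$ is the composition of a quasiconformal homeomorphism of the plane and of a holomorphic function. Using Lemma \ref{lemJordan} and the theorems of Riemann and Carath\'eodory, we can then write
\[
\overline c=F\circ\Phi,
\]
where $\Phi:\overline E\to\overline{\mathbb D}$ is an orientation-preserving homeomorphism, and $F$ is continuous in $\overline{\mathbb D}$ and holomorphic in $\mathbb D$. The curve $F|_{\partial\mathbb D}$ has length $\int_{\partial E}|dc|$. The maps $F$ and $\overline c|_E$ have the same multiplicity function, so that $\int_{\mathbb D}|F'|^2=\int_Ew$.

By Proposition \ref{propIslands}, it remains to exclude an island $V$ of $F$ over a disk of radius $r$. Let $\overline z$ be the center of that disk and let $V':=\Phi^{-1}(V)$. The map $F$ is proper from $V$ onto the disk, and conjugation reverses orientation. Hence the Brouwer degree satisfies
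\[
\deg(c,V',z)\le-1.
\]
On the other hand, $V'$ is relatively compact in $E$. For $x\in\partial V'$, we thus have
\[
|c(x)-x|=\rho(x)<r=|c(x)-z|.
\]
The linear homotopy between $c$ and the identity therefore avoids $z$ on $\partial V'$. This gives $\deg(c,V',z)=\deg(\mathrm{id},V',z)\ge0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thmComparison}}

We claim that, for every regular value $r$ such that $G(r)<0$,
\begin{equation}\label{eqClaim}
\gamma(r)-2\pi r\ge\frac{G(r)}{r}.
\end{equation}
If $\kappa(r)\ge1$, Identity \eqref{eqIdentity} and the inequalities $W\ge0$ and $D\ge0$ give
\[
\gamma-2\pi r\ge\left(1-\frac1\kappa\right)\frac Gr\ge\frac Gr.
\]
If $\kappa(r)<1$, we even have $\gamma\ge2\pi r$. Otherwise, since $h<D/r$, Proposition \ref{propLength} would give $\ell^2<2\pi D+D^2/r^2$, in contradiction with Proposition \ref{propCenterIso}. This proves the claim.

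By \eqref{eqCoarea} and \eqref{eqClaim}, $G(r)/r$ is non-decreasing in every open interval where $G<0$. Let us assume that $G(r_2)<0$, and let $]r_1,r_2]$ be the largest such interval in which $G<0$. It is not empty, since $G$ is left-continuous. The limit of $G(r)/r$ as $r$ decreases to $r_1$ is non-negative. Indeed, if $r_1=0$, this follows from $G(r)\ge-\pi r^2$. If $r_1>0$, then $G(r_1)\ge0$, and $G$ can only jump upwards. Monotonicity now gives $G(r_2)\ge0$, a contradiction. \qed

\medskip

For the case of equality, we need a remainder term.

\begin{cor}\label{corRemainder}
If $r\in\,]0,R[$ satisfies $m\,r\,T(r)\ge3$, then
\[
|\Omega|\ge\pi R^2+\frac12D(r)\log\frac Rr.
\]
\end{cor}

\begin{proof}
By \eqref{eqRiccati}, $\kappa=r(1+\eps T^2)/T-1\ge m\,r\,T-1$. Hence $\kappa\ge2$ in $[r,R[$. Since $G\ge0$, Identity \eqref{eqIdentity} gives $\gamma(r')-2\pi r'\ge D(r)/(2r')$ for almost every $r'\in[r,R[$. We conclude by integrating \eqref{eqCoarea}.
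\end{proof}

\section{Analysis of the Riccati equation}\label{secRiccati}

\subsection{Choice of the weights}

Given a small $\delta>0$, we choose a monotone weight $\eps_\delta$ as follows.
\begin{enumerate}
\item If $\F=p\,\Delta^N_p$, then $\eps_\delta=1$ in $[0,\delta/2]$ and $\eps_\delta=p-1$ in $[\delta,\infty[$.
\item If $\F=\mathcal M^-_\theta$, then $\eps_\delta=1$ in $[0,t_1]$ and $\eps_\delta=\theta$ in $[t_1+\delta,\infty[$.
\end{enumerate}
The constants $m$ and $M$ do not depend on $\delta$. We denote the profile by $T_\delta:[0,R_\delta[\,\to\mathbb R$, and we set $T_*:=-u_*'/u_*$ in $[0,R_*[$.

\begin{lem}\label{lemAdmissible}
For $\delta$ small enough, $\eps_\delta$ is admissible and $T_\delta(r)\ge r/(1+M)$.
\end{lem}

\begin{proof}
We drop the index $\delta$ and we set $g:=T/r$. Then
\[
r\,g'=T'-g\qquad\mbox{and}\qquad T'=T^2+\frac{1-g}{\eps(T)}.
\]
Near $0$, $g=\frac12+\frac{r^2}{16}+O(r^4)$. At a point where $g=1/(1+M)$, we would have $T'-g\ge T^2>0$. Hence $g>1/(1+M)$ in $]0,R[$.

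Admissibility is equivalent to $g\le H(T)$, where
\[
H(t):=\frac{1+\eps(t)\,t^2}{1+\min\{1,\eps(t)\}}.
\]
The function $H$ is smooth, since $\eps-1$ does not change sign. Near $0$, $H(T)=\frac12+\frac{r^2}8+O(r^4)>g$. Let us assume that there is a first $r_0>0$ where $g=H(T)$. At this point, $T'=g/\max\{1,\eps\}$, so that $T'>0$ and $g'\le0$. Since $(g-H(T))'\ge0$ at $r_0$, we must have $H'(T(r_0))\le0$.

If $p\ge2$, we clearly have $H'>0$ in $]0,\infty[$. If $\eps\le1$,
\[
H'=\frac{2\eps t}{1+\eps}+\frac{\eps'\,(t^2-1)}{(1+\eps)^2},
\]
which is positive when $0<t\le1$ or $\eps'(t)=0$. For $\delta<1$, this rules out $r_0$ when $p<2$. For the Pucci operator, it only leaves the possibility $T(r_0)\in[t_1,t_1+\delta]$.

In that last case, $T$ is increasing in $[0,r_0]$. Since $J_1'=J_0-J_1/r$ vanishes at $t_1$, we have $T(t_1)=t_1$, and so $r_0\ge t_1$. It follows that
\[
g(r_0)\le1+\frac\delta{t_1},\qquad\mbox{whereas}\qquad H(T(r_0))\ge\frac{1+\theta t_1^2}{1+\theta}>1.
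\]
This is impossible for small $\delta$.
\end{proof}

\begin{lem}\label{lemConvergence}
As $\delta\to0$, we have $\liminf R_\delta\ge R_*$, and $T_\delta\to T_*$ locally uniformly in $[0,R_*[$. For each $r<R_*$, the functions $q$ and $\kappa$ associated with $\eps_\delta$ are bounded in $]0,r]$, from above and away from $0$, uniformly for small $\delta$.
\end{lem}

\begin{proof}
Let $r_\delta$ be the point where $T_\delta$ takes the value $\delta$ in case (1), and $t_1+\delta$ in case (2). In case (1), $r_\delta\le(1+M)\delta$. In case (2), $T_\delta=T_*$ in $[0,t_1]$. Moreover, admissibility shows that $T_\delta/r$ is non-decreasing, so that $t_1\le r_\delta\le t_1+\delta$. In both cases, $T_\delta-T_*=O(\delta)$ uniformly in $[0,r_\delta]$.

Beyond $r_\delta$, both functions solve \eqref{eqRiccati} with the same constant $\eps_\infty$ in place of $\eps$. Their difference $d$ satisfies
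\[
d'=\left(T_\delta+T_*-\frac1{\eps_\infty r}\right)d,
\]
and the first two statements follow from Gr\"onwall's lemma. The last one follows from $q\le M$, $T_\delta/r\ge1/(1+M)$ and $T_\delta'\le1/m+T_\delta^2$.
\end{proof}

Passing to the limit in $T_\delta'\ge T_\delta/(Mr)\ge1/(M+M^2)$, we see that $T_*$ is an increasing homeomorphism from $[0,R_*[$ onto $[0,\infty[$. Therefore $T_\delta^{-1}\to T_*^{-1}$ locally uniformly in $[0,\infty[$.

\begin{cor}\label{corDisk}
The disk $B$ of center $0$ and radius $R_*$ satisfies $\Lambda(B)=1$.
\end{cor}

\begin{proof}
In case (2), $T_*/r$ is non-decreasing and equals $1$ at $t_1$. Hence $u_*''\le0$ in $[0,t_1]$ and $u_*''\ge0$ in $[t_1,R_*]$. Thus, in both cases, $u_*(|x|)$ is a $C^2$ solution of $\F u+u=0$, whose Hessian at $0$ is a multiple of the identity. It follows that $\Lambda(B)\ge1$.

Let now $v$ be a positive supersolution in $B$ for some $\Lambda>1$, and let $1<\lambda<\sqrt\Lambda$.  The function $u_*(\lambda|x|)$ vanishes on the circle of radius $R_*/\lambda$. A positive multiple of it therefore touches $v$ from below at a point $x$ inside this circle. Inequality \eqref{eqSuper} gives $(\Lambda-\lambda^2)v(x)\le0$, which is absurd.
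\end{proof}

\subsection{Proof of the main theorem}

Using the Riemann mapping theorem, we exhaust $\Omega$ by an increasing sequence of smooth simply connected domains $\Omega^n$. We choose $\delta_n\to0$, and we use the index $n$ for the objects associated with $\eps_{\delta_n}$. According to Proposition \ref{propExistence}, there exist $\Lambda_n>0$ and a positive function $u_n\in C^\infty(\overline{\Omega^n})$, vanishing on the boundary, such that
\begin{equation}\label{eqApprox}
\mathrm{tr}\left(a_n\left(\frac{\nabla u_n}{\sqrt{\Lambda_n}\,u_n}\right)D^2u_n\right)+\Lambda_nu_n=0.
\end{equation}
The function $x\mapsto u_n(x/\sqrt{\Lambda_n})$ solves \eqref{eqPDE} in $\sqrt{\Lambda_n}\,\Omega^n$. Theorem \ref{thmComparison} and Lemma \ref{lemAdmissible} therefore give
\[
\Lambda_n\,|\Omega^n|\ge\pi R_n^2.
\]

The sequence $(\Lambda_n)$ is bounded, because all the domains contain a fixed disk \cite[Lemma 1.1]{BNV}. We normalize $u_n$ to equal $1$ at a fixed point of $\Omega^1$. We then apply the Harnack inequality and the interior $C^{1,\alpha}$ estimate for planar equations \cite[Corollary 9.25 and Theorem 12.4]{GT}, whose constants do not depend on the regularity of the coefficients. Along a subsequence, $\Lambda_n\to\Lambda_\infty$ and $u_n\to u$ in $C^1_{\rm loc}(\Omega)$, with $u>0$. By Lemma \ref{lemConvergence}, $\Lambda_\infty|\Omega|\ge\pi R_*^2$. By Proposition \ref{propLimit}, $u$ is a supersolution for $\Lambda_\infty$. Hence
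\[
\Lambda(\Omega)\ge\Lambda_\infty\ge\frac{\pi R_*^2}{|\Omega|}=\Lambda(\Omega^*).
\]

Let us now assume that equality holds. After a dilation, $\Lambda_\infty=1$ and $|\Omega|=\pi R_*^2$. Let $\rho_n$, $c_n$ and $D_n$ be associated with the rescaled functions $u_n(\cdot/\sqrt{\Lambda_n})$. For every $r<R_*$ close enough to $R_*$, Corollary \ref{corRemainder} applies when $n$ is large, and shows that $D_n(r)\to0$. By \eqref{eqQR} and Lemma \ref{lemConvergence},
\[
\int_{\{\rho_n<r\}}|\nabla c_n|^2\,dx\to0.
\]
The functions $\rho_n$ converge locally uniformly in $\Omega$ to $\rho:=T_*^{-1}(|\nabla u|/u)<R_*$. Likewise, $c_n$ converges locally uniformly to a map $c$ such that $|x-c(x)|=\rho(x)$. Each compact subset of $\Omega$ is thus contained in $\{\rho_n<r\}$ for some $r<R_*$ and all large $n$. Consequently $\nabla c_n\to0$ in $L^2_{\rm loc}(\Omega)$, and $c$ is constant. We conclude that $\Omega$ is contained in the disk of center $c$ and radius $R_*$, which has the same area. If $\Omega$ is Lipschitz, it is the interior of its closure, and it coincides with this disk. \qed

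\appendix

\section{Existence for the smooth equations}\label{appExistence}

\begin{prop}\label{propExistence}
Let $\eps$ be a weight and let $\Omega$ be a bounded planar domain with a $C^\infty$ boundary. There exist $\Lambda>0$ and $u\in C^\infty(\overline\Omega)$, positive in $\Omega$ and vanishing on $\partial\Omega$, such that
\[
\mathrm{tr}\left(a\left(\frac{\nabla u}{\sqrt\Lambda\,u}\right)D^2u\right)+\Lambda u=0.
\]
\end{prop}

\begin{proof}
Let $b$ be a H\"older continuous field of symmetric matrices on $\overline\Omega$, with $mI\le b\le MI$. By the Krein-Rutman theorem, the Dirichlet problem $\mathrm{tr}(b\,D^2u)+\Lambda u=0$ has a unique eigenpair $(\Lambda_b,u_b)$ such that $u_b>0$ and $\max u_b=1$. We use the following estimates, in which $C$ and $\alpha\in\,]0,1[$ depend only on $\Omega$, $m$ and $M$.
\begin{enumerate}
\item We have $C^{-1}\le\Lambda_b\le C$, by \cite[Theorem 3.7]{GT} and \cite[Lemma 1.1]{BNV}.
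\item We have $\|u_b\|_{C^{1,\alpha}(\overline\Omega)}\le C$. This is Nirenberg's estimate for uniformly elliptic equations in two variables; see \cite{N} and \cite[Section 12.2]{GT}.
\item We have $u_b+|\nabla u_b|\ge C^{-1}$ in $\overline\Omega$. Indeed, by (2), the maximum of $u_b$ is attained at a definite distance from $\partial\Omega$. The Harnack inequality and Hopf's barrier then bound $u_b$ from below by a fixed multiple of the distance to $\partial\Omega$. This bounds $|\nabla u_b|$ from below on $\partial\Omega$, and we conclude by (2).
\end{enumerate}
Since $\eps$ is constant near $\infty$, the function $(v,\xi)\mapsto a(\xi/v)$ extends smoothly to $([0,\infty[\,\times\mathbb R^2)\setminus\{0\}$. Therefore
\[
\mathcal T(b):=a\left(\frac{\nabla u_b}{\sqrt{\Lambda_b}\,u_b}\right)
\]
is bounded in $C^\alpha(\overline\Omega)$, independently of $b$.

Let $\mathcal K$ be the closed convex subset of $C^{\alpha/2}(\overline\Omega)$ consisting of the symmetric fields $b$ with $mI\le b\le MI$. Then $\mathcal T(\mathcal K)$ is a relatively compact subset of $\mathcal K$. By the Schauder estimates and the uniqueness of the eigenpair, $b\mapsto(\Lambda_b,u_b)$ is continuous from $\mathcal K$ to $\mathbb R\times C^2(\overline\Omega)$, so that $\mathcal T$ is continuous. The Schauder fixed point theorem gives $b$ such that $\mathcal T(b)=b$. Iterating the Schauder estimates, we find that $u_b\in C^\infty(\overline\Omega)$.
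\end{proof}

\section{Passage to the limit}\label{appLimit}

\begin{prop}\label{propLimit}
Let $u_n$ be positive solutions of \eqref{eqApprox}, with $\delta_n\to0$. Assume that $\Lambda_n\to\Lambda_\infty>0$ and that $u_n\to u>0$ in $C^1_{\rm loc}(\Omega)$. Then $u$ is a supersolution for $\Lambda_\infty$.
\end{prop}

\begin{proof}
Let $u-\varphi$ have a local minimum at $x_0$. Let $Q$ be the second-order Taylor polynomial of $\varphi-\eta|x-x_0|^2$ at $x_0$, where $\eta>0$ is small and such that $D^2Q$ is invertible. Then $u-Q$ has a strict local minimum at $x_0$. It is enough to prove \eqref{eqSuper} for $Q$, and then to let $\eta$ tend to $0$.

The function $u_n-Q$ has a local minimum at a point $x_n\to x_0$. There, $\nabla u_n=\nabla Q$ and $D^2u_n\ge D^2Q$, so that
\[
\mathrm{tr}\left(a_n\,D^2Q\right)+\Lambda_nu_n(x_n)\le0,
\]
where $a_n$ denotes the coefficient matrix in \eqref{eqApprox} at $x_n$. For the Pucci operator, $\theta I\le a_n\le I$ and the result follows. For the normalized $p$-Laplacian, it follows when $\nabla Q(x_0)\neq0$, since $a_n$ then tends to $I+(p-2)\,e\otimes e$, with $e=\nabla Q(x_0)/|\nabla Q(x_0)|$.

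There remains the case $\nabla Q(x_0)=0$. For small $z$, the function $u-Q(\cdot-z)$ has a local minimum at a point $x_z$, which tends to $x_0$ as $z\to0$. Let us first assume that $x_z\neq x_0+z$ along a sequence tending to $0$. Then $\nabla Q(x_z-z)\ne0$, and the previous case gives unit vectors $e_z$ such that
\[
\Delta Q+(p-2)D^2Q(e_z,e_z)+\Lambda_\infty u(x_z)\le0.
\]
We conclude by taking a limit point of $(e_z)$.

Otherwise, $\nabla u(x_0+z)=0$ for all small $z$, and $u$ is constant near $x_0$. For each $\eta'>0$, the function $u_n+\eta'|x-x_0|^2$ then has a local minimum at points tending to $x_0$. At these points, \eqref{eqApprox} gives $\Lambda_nu_n\le4M\eta'$. Since $\eta'$ is arbitrary, this contradicts $\Lambda_\infty u(x_0)>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} L.~Ahlfors. Zur Theorie der \"Uberlagerungsfl\"achen. \emph{Acta Math.}, 65:157--194, 1935.

\bibitem{AQ} H.~Ammari and J.~Qiu. On the Dirac Faber-Krahn conjecture. Preprint, arXiv:2610.08665, 2026.

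\bibitem{AIM} K.~Astala, T.~Iwaniec, and G.~Martin. \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}. Princeton University Press, 2009.

\bibitem{BNV} H.~Berestycki, L.~Nirenberg, and S.~R.~S. Varadhan. The principal eigenvalue and maximum principle for second-order elliptic operators in general domains. \emph{Comm. Pure Appl. Math.}, 47:47--92, 1994.

\bibitem{BD} I.~Birindelli and F.~Demengel. First eigenvalue and maximum principle for fully nonlinear singular operators. \emph{Adv. Differential Equations}, 11:91--119, 2006.

\bibitem{BL} I.~Birindelli and F.~Leoni. Symmetry minimizes the principal eigenvalue: an example for the Pucci's sup operator. \emph{Math. Res. Lett.}, 21:953--967, 2014.

\bibitem{BEQ} J.~Busca, M.~J. Esteban, and A.~Quaas. Nonlinear eigenvalues and bifurcation problems for Pucci's operators. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 22:187--206, 2005.

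\bibitem{CLPS} B.~Colbois, C.~L\'ena, L.~Provenzano, and A.~Savo. A reverse Faber-Krahn inequality for the magnetic Laplacian. \emph{J. Math. Pures Appl.}, 192, 2024.

\bibitem{CF} G.~Crasta and I.~Fragal\`a. The Brunn-Minkowski inequality for the principal eigenvalue of fully nonlinear homogeneous elliptic operators. \emph{Adv. Math.}, 359, 2020.

\bibitem{CFK} G.~Crasta, I.~Fragal\`a, and B.~Kawohl. On the first eigenvalue of the normalized $p$-Laplacian. \emph{Proc. Amer. Math. Soc.}, 148:577--590, 2020.

\bibitem{EM} J.~M. Espinar and L.~Mazet. Characterization of $f$-extremal disks. \emph{J. Differential Equations}, 266:2052--2077, 2019.

\bibitem{GM} J.~A. G\'alvez and P.~Mira. Uniqueness of immersed spheres in three-manifolds. \emph{J. Differential Geom.}, 116:459--480, 2020.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.

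\bibitem{KKK} B.~Kawohl, S.~Kr\"omer, and J.~Kurtz. Radial eigenfunctions for the game-theoretic $p$-Laplacian on a ball. \emph{Differential Integral Equations}, 27:659--670, 2014.

\bibitem{N} L.~Nirenberg. On nonlinear elliptic partial differential equations and H\"older continuity. \emph{Comm. Pure Appl. Math.}, 6:103--156, 1953.

\bibitem{PS} Y.~Peres and S.~Sheffield. Tug-of-war with noise: a game-theoretic view of the $p$-Laplacian. \emph{Duke Math. J.}, 145:91--120, 2008.

\bibitem{PI} G.~Pestov and V.~Ionin. On the largest possible circle imbedded in a given closed curve. \emph{Dokl. Akad. Nauk SSSR}, 127:1170--1172, 1959.

\bibitem{S} L.~A. Santal\'o. \emph{Integral Geometry and Geometric Probability}. Addison-Wesley, 1976.

\end{thebibliography}

\end{document}
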